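\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\mcal}[1]{\mathcal{#1}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Bl}{Bl}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title{Principalization by blow-ups of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer a question of Koll\'ar and Voisin. In characteristic zero, every smooth subvariety of a smooth projective variety becomes a component of the smooth zero scheme of a regular section of a vector bundle, after blowing up such zero schemes of smaller dimension. We also show that every nonzero ideal sheaf can be principalized by blow-ups whose centers are transversal intersections of two smooth divisors. In particular, sequences of these blow-ups dominate all birational modifications.
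\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over a field $k$ of characteristic zero. Following \cite{KV}, a smooth subscheme of pure codimension $c$ is called a \emph{complete bundle-section}, or \emph{cbs}, if it is the zero scheme of a section of a vector bundle of rank $c$. It need not be connected. Koll\'ar and Voisin prove that algebraic cycles below the middle dimension are smoothable, and the main geometric step in their proof turns a smooth subvariety into a component of a cbs. They ask whether this is always possible.

\begin{question}[{\cite[\S 4]{KV}}]\label{question}
Let $Z\subset X$ be a smooth subvariety. Is there a sequence of blow-ups $X_r\to\cdots\to X_0=X$, with centers that are smooth complete bundle-sections of dimension less than $\dim Z$, such that the strict transform of $Z$ is a connected component of a smooth complete bundle-section in $X_r$?
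\end{question}

They show that the answer is yes when $\dim Z<\frac14\dim X$ \cite[Theorems 1.9 and 4.2]{KV}. This suffices for the application to cycles, where $X$ may be replaced by $X\times\P^N$. Our first result removes the restriction.

\begin{theorem}\label{thmA}
Question \ref{question} has a positive answer for all $Z$ and $X$.
\end{theorem}

Without a restriction on dimensions, one can hope to carry out a whole resolution process using special centers. The most special ones are the transversal intersections of two smooth divisors, and these turn out to be enough.

\begin{theorem}\label{thmB}
Let $I\subset\O_X$ be a nonzero ideal sheaf. There is a sequence of blow-ups $X_r\to\cdots\to X_0=X$ such that
\begin{enumerate}
\item each center is the transversal intersection of two smooth divisors, and
\item $I\O_{X_r}$ is the ideal of a divisor with simple normal crossing support.
\end{enumerate}
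\end{theorem}

With arbitrary smooth centers this is Hironaka's theorem \cite{Hir64}, which we use. Centers of codimension two are known to suffice for toric varieties, by De Concini and Procesi \cite{DCP}, and for monomial ideals, by Goward \cite{Gow}. In a related direction, Tevelev \cite{Tev} showed that resolutions can be induced by toric morphisms after changing the ambient space. In Theorem \ref{thmB} the ideal is arbitrary and the ambient variety is the given one.

As in \cite{Hir68} and \cite{KV}, we cut with general hypersurfaces through $Z$ and treat their singular loci by induction on dimension. The difficulty is that the inductive step blows up more than was asked for, and the additional centers may meet everything constructed so far. We therefore prove a stronger statement, which says that the additional centers are generic relative to the blow-up we wanted. To express this, we take the coefficients of the hypersurfaces to be indeterminates and allow vector fields to differentiate them. The condition is that every logarithmic vector field tangent to $Z$ lifts through the construction. This is a form of logarithmic smoothness \cite{Kato}, a notion whose use in principalization was developed in \cite{ATW}.

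The basic computation is Proposition \ref{generic}, and Theorem \ref{thmA} is deduced from it in Section \ref{cbs}. Theorem \ref{thmB} needs one more construction, Proposition \ref{divisor}, which deals with sections of a line bundle that are defined on a divisor and do not extend to $X$. In the final section we apply Theorem \ref{thmB} to rational maps and to singular subvarieties, and we show that three natural strengthenings of the theorems are false.

\section{Preliminaries}

A \emph{pair} $(X,D)$ consists of a smooth irreducible projective variety $X$ over a field $K=k(t_1,\dots,t_N)$, where the $t_i$ are indeterminates, and a reduced simple normal crossing divisor $D$, the \emph{boundary}. We usually omit $D$ from the notation. A \emph{monomial} is a local equation of an effective divisor supported on $D$. A \emph{stratum} is $X$ itself or a connected component of an intersection of components of $D$.

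We say that a derivation \emph{preserves} a closed subscheme if it maps its ideal into itself. Write $\Theta_X$ for the sheaf of $k$-linear derivations of $\O_X$ which preserve $D$, and $\Theta_X(C)$ for the subsheaf of those which also preserve $C$. These derivations need not be $K$-linear.

We use two elementary facts. First, in characteristic zero a derivation preserves an effective divisor if and only if it preserves each component. In particular, $\theta(g)/g$ is regular if $g$ is a monomial and $\theta\in\Theta_X$. Second, a derivation preserves a reduced subscheme as soon as it does so along a dense open subset of that subscheme.

The sheaf $\Omega_{X/k}$ is locally free of finite rank. Any part of a regular system of parameters at a point $x$ can be completed to \emph{coordinates}, that is, to functions $x_i$ whose differentials form a basis of $\Omega_{X/k}$ near $x$. Suppose that these include equations of the components of $D$ through $x$. Then $\Theta_X$ has a basis consisting of $x_i\partial/\partial x_i$ for these equations and $\partial/\partial x_i$ for the other coordinates.

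Functions $z_1,\dots,z_a$ vanishing at $x$ are \emph{transversal} at $x$ if, together with the equations of the components of $D$ through $x$, they form part of a regular system of parameters.

\begin{lemma}\label{criterion}
Functions $z_1,\dots,z_a$ vanishing at $x$ are transversal if and only if there are $\theta_1,\dots,\theta_a\in\Theta_{X,x}$ such that the matrix $(\theta_jz_i)$ is invertible.
\end{lemma}
\begin{proof}
If they are transversal, take $\theta_j=\partial/\partial z_j$. Conversely, let $m_l$ be the boundary equations and suppose that $\sum c_iz_i+\sum c'_lm_l\in\m_x^2$. Applying the $\theta_j$ gives $c_i\in\m_x$ for all $i$. Then $c_l'\in\m_x$, because $D$ has normal crossings.
\end{proof}

Let $S$ be a stratum. A closed subscheme $C\subset S$ of pure dimension is \emph{transversal in $S$} if its ideal in $X$ is locally generated by the boundary equations of $S$ and some transversal functions. For $S=X$ we simply call $C$ transversal. We call $C\neq X$ a \emph{center} if it is transversal in some stratum. Centers may be empty or disconnected. The blow-up $\Bl_CX$ is again a pair, whose boundary is the preimage of $D\cup C$. If $C$ is a divisor, the blow-up changes at most the boundary.

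\begin{lemma}\label{blowup}
Let $C$ be a center. Local sections of $\Theta_X(C)$ extend to sections of $\Theta_{\Bl_CX}$, and these extensions generate $\Theta_{\Bl_CX}$.
\end{lemma}
\begin{proof}
Choose coordinates as above with $I_C=(x_1,\dots,x_c)$. Consider the chart with $e=x_1$ and $x_i'=x_i/x_1$ for $1<i\leq c$. If $\theta\in\Theta_X(C)$, then $\theta x_i'=(\theta x_i-x_i'\theta x_1)/x_1$ is regular. The extension preserves the pullbacks of $D$ and $C$, so it preserves the new boundary.

In the chart we have
$$
\sum_{i\leq c}x_i\frac{\partial}{\partial x_i}=e\frac{\partial}{\partial e},\qquad
x_i\frac{\partial}{\partial x_i}=x_i'\frac{\partial}{\partial x_i'},\qquad
x_1\frac{\partial}{\partial x_i}=\frac{\partial}{\partial x_i'}\qquad(1<i\leq c).
$$
The first two derivations lie in $\Theta_X(C)$, and so does the third if $x_i$ is not a boundary equation. Together with the basis elements of $\Theta_X$ for $i>c$, they generate $\Theta_{\Bl_CX}$.
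\end{proof}

\begin{definition}
A \emph{morphism of pairs} $f:(X,D)\to(Y,B)$ is a dominant morphism of $k$-schemes, compatible with an inclusion of the ground fields, such that $f^{-1}(B)\subset D$ as sets. A \emph{lift} at $x\in X$ of a germ $\theta\in\Theta_{Y,f(x)}$ is a germ $\tilde\theta\in\Theta_{X,x}$ with $\tilde\theta\circ f^*=f^*\circ\theta$. We say that $f$ is \emph{submersive} if lifts exist for all $x$ and $\theta$.
\end{definition}

All statements about lifts below are meant in this local sense, at every point of the source. It is enough to lift a set of generators. If $\theta$ preserves a subscheme, then every lift preserves its scheme-theoretic preimage. Composites of submersive morphisms are submersive. By Lemma \ref{criterion}, the preimage of a transversal subscheme under a submersive morphism is transversal of the same codimension.

\begin{corollary}\label{factor}
Let $F\to X$ be a morphism of pairs and $C\subset X$ a center. Suppose that $I_C\O_F$ is locally generated by a monomial and that every germ of $\Theta_X(C)$ lifts to $F$. Then $F\to X$ factors through a submersive morphism $F\to\Bl_CX$.
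\end{corollary}
\begin{proof}
The factorization is given by the universal property of blowing up. A lift of $\theta\in\Theta_X(C)$ is also a lift of its extension to $\Bl_CX$, since the function fields of $X$ and $\Bl_CX$ agree. Now apply Lemma \ref{blowup}.
\end{proof}

\begin{remark}\label{specialize}
Our constructions start over $k$ and end over some field $k(t_1,\dots,t_N)$. To return to $k$, spread out the finitely many varieties, bundles, sections and identities of ideals over a nonempty open set $U\subset\A^N_k$. Shrink $U$ so that all the smooth schemes involved, and their intersections with boundary strata, are smooth over $U$ of the same relative dimensions. The blow-ups then commute with passage to fibers. Since $k$ is infinite, we may take the fiber over a point of $U(k)$. An irreducible smooth divisor may become disconnected in this fiber, which does not affect the statements of the theorems.
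\end{remark}

\section{Generic hypersurfaces}

Let $X$ be a pair over $K$ and $S$ a stratum. Let $C\subset T$ be transversal in $S$, with $C$ of codimension $a\geq1$ in $T$. Choose a line bundle $A$ such that $I_C\otimes A$ is generated by global sections $f_1,\dots,f_N$. Extend the ground field by new indeterminates $t_1,\dots,t_N$, write $X_t$ for the resulting pair, and set
$$
h=\sum t_lf_l,\qquad H=T\cap\{h=0\}\subset X_t.
$$
A germ of $\Theta_X$ lifts to $X_t$ with arbitrarily prescribed values on the $t_l$. We use the same letter for a line bundle and its pullbacks.

\begin{proposition}\label{generic}
The singular locus $\Gamma$ of $H$ is transversal in $S$. It lies in $C$, and has codimension $a$ there if it is nonempty. Let $Y=\Bl_\Gamma X_t$, with exceptional divisor $E$, and denote strict transforms by primes.
\begin{enumerate}
\item The subschemes $C'\subset H'\subset T'$ are transversal in $S'$, and $H'$ is the divisor in $T'$ of a section of $A(-2E)|_{T'}$.
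\item We have $I_C\O_Y=I_{C'}(-E)$.
\item Every germ of $\Theta_X$ preserving $C$ and $T$ has a lift to $Y$ preserving $C'$, $H'$ and $T'$.
\item If $S=X$ and $T$ is a cbs in $X$, then $H'$ is a cbs in $Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
At a point of $H\setminus C$, some $\partial h/\partial t_l=f_l$ is a unit. Since $\partial/\partial t_l$ kills the equations of $T$, Lemma \ref{criterion} shows that $H$ is transversal in $S$ there.

Near a point of $C$, trivialize $A$ and choose coordinates on $X$ with
$$
I_T=(w_1,\dots,w_b),\qquad I_C=(w_1,\dots,w_b,z_1,\dots,z_a).
$$
Here the $w_j$ include the boundary equations of $S$, while the remaining $w_j$ and the $z_i$ are transversal. Expanding each $f_l$ in these generators gives
$$
h=\sum_{i=1}^au_iz_i+\sum_{j=1}^bv_jw_j,
$$
where the $u_i$ and $v_j$ are linear forms in the $t_l$ with coefficients in $\O_X$. As the $f_l$ generate $I_C$, these forms are linearly independent at every point of $C$. Hence there are derivations $\sum\phi_l\,\partial/\partial t_l$ taking any prescribed values on the $u_i$. By Lemma \ref{criterion}, the subscheme $\{w=z=u=0\}$ is transversal in $S$.

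In $T$ the equation of $H$ is $\sum u_iz_i=0$. Thus $H$ is singular along $\{w=z=u=0\}$, and it is transversal in $S$ at points of $C$ where some $u_i$ is a unit. This proves the assertions on $\Gamma$.

(1) and (2). Over a point of $\Gamma$, the variety $Y$ is covered by charts in which the equation $e$ of $E$ is one of the $w_j,z_i,u_i$. Put $w'=w/e$, $z'=z/e$ and $u'=u/e$. Then $I_{T'}=(w')$ and $I_{C'}=(w',z')$, which gives (2). In a chart meeting $T'$, one of the $z_i'$ or $u_i'$ equals $1$. The function $\sum u_i'z_i'$ can then replace the corresponding $u_i'$ or $z_i'$ as a coordinate. It follows that
\begin{equation}\label{ideal}
I_{H'}=\Bigl(w_1',\dots,w_b',\ \sum u_i'z_i'\Bigr),
\end{equation}
and this gives (1).

(3). Let $\theta$ preserve $C$ and $T$. Locally $\theta f_l=\sum_mg_{lm}f_m$. Extend $\theta$ to $X_t$ by
$$
\theta t_m=-\sum_lt_lg_{lm}.
$$
Then $\theta h=0$, so $\theta$ preserves $H$. Write $\theta z_i\equiv\sum_jc_{ij}z_j$ modulo $I_T$. The equation $\theta h=0$ gives
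$$
\sum_j\Bigl(\theta u_j+\sum_iu_ic_{ij}\Bigr)z_j\in I_T .
$$
The $z_j$ form a regular sequence modulo $I_T$, so the coefficients lie in $I_C$. Therefore $\theta$ preserves $\Gamma$, and it extends to $Y$ by Lemma \ref{blowup}. The extension preserves the strict transforms, since it does so outside $E$.

(4). Let $T$ be the zero scheme of a section $s$ of a bundle $\mcal V$ of rank $b$. We may take the $w_j$ to be the local components of $s$. Consider
$$
\varphi=(s,h):\mcal F=\mcal V^\vee\oplus A^{-1}\longrightarrow I_\Gamma .
$$
In a local basis, $\varphi(\epsilon_j)=w_j$ for $1\leq j\leq b$ and $\varphi(\epsilon_0)=h$. The kernel of $\mcal F|_\Gamma\to I_\Gamma/I_\Gamma^2$ is a line subbundle $\mcal K$, locally spanned by $\kappa=\epsilon_0-\sum v_j\epsilon_j$.

On $Y$, let $\mcal F'\subset\mcal F(2E)$ be the subsheaf of sections whose restriction to $E$ lies in $\mcal K(2E)$. It is locally free of rank $b+1$, with basis $e^{-1}\epsilon_1,\dots,e^{-1}\epsilon_b,e^{-2}\kappa$ near $E$. The map $\varphi$ sends this basis to the generators in (\ref{ideal}). Hence $\varphi$ defines a section of $(\mcal F')^\vee$ with zero scheme $H'$.
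\end{proof}

\section{Complete bundle-sections}\label{cbs}

The following is the form of Theorem \ref{thmA} which can be proved by induction.

\begin{proposition}\label{cbsprop}
Let $X$ be a pair and $Z\neq X$ a transversal subscheme of dimension $d$. There are a morphism $X'\to X$ and a transversal cbs $T\subset X'$ of dimension $d$ with the following properties.
\begin{enumerate}
\item The morphism is a composite of extensions of the ground field by indeterminates and blow-ups of transversal complete bundle-sections of dimension less than $d$.
\item We have $I_Z\O_{X'}=I_{Z'}(-G)$, where $G$ is an effective divisor supported on the boundary and $Z'$ is a union of connected components of $T$.
\item Every germ of $\Theta_X(Z)$ has a lift to $X'$ preserving $T$.
\end{enumerate}
Moreover, $\Bl_TX'\to X$ factors through a submersive morphism $\Bl_TX'\to\Bl_ZX$.
\end{proposition}
\begin{proof}
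The last assertion follows from (2) and (3), by Lemma \ref{blowup} and Corollary \ref{factor}. For the rest, assume that the proposition holds for all pairs and all transversal subschemes of dimension less than $d$.

Let $c$ be the codimension of $Z$. For $0\leq b\leq c$ we construct a morphism $X_b\to X$ as in (1) and transversal subschemes $Z_b\subset T_b$ of $X_b$, of codimensions $c$ and $b$, such that
\begin{itemize}
\item $T_b$ is a cbs;
\item $I_Z\O_{X_b}=I_{Z_b}(-G_b)$, with $G_b$ effective and supported on the boundary;
\item every germ of $\Theta_X(Z)$ has a lift preserving $Z_b$ and $T_b$.
\end{itemize}
Start with $X_0=T_0=X$ and $Z_0=Z$.

Given the data for $b<c$, apply Proposition \ref{generic} to $Z_b\subset T_b$. We obtain a transversal center $\Gamma$ of dimension less than $d$, and transversal subschemes $Z_b'\subset H'$ of $Y=\Bl_\Gamma (X_b)_t$, where $H'$ is a cbs of codimension $b+1$.

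If $\Gamma$ is empty, as it is when $d=0$, let $f:X_{b+1}\to Y$ be the identity. Otherwise apply the inductive hypothesis, including its last assertion, to $\Gamma$. This gives a morphism $X_{b+1}\to (X_b)_t$ which factors through a submersive morphism
$$
f:X_{b+1}\longrightarrow Y .
$$
All the blow-ups in $X_{b+1}\to (X_b)_t$ are along transversal complete bundle-sections of dimension at most $\dim\Gamma<d$.

Put $Z_{b+1}=f^{-1}(Z_b')$ and $T_{b+1}=f^{-1}(H')$. Since $f$ is submersive, these are transversal of codimensions $c$ and $b+1$. Pulling back the section which defines $H'$ shows that $T_{b+1}$ is a cbs. The formula for $I_Z\O_{X_{b+1}}$ follows from Proposition \ref{generic}(2). A germ preserving $Z_b$ and $T_b$ lifts to a germ on $Y$ preserving $Z_b'$ and $H'$, by Proposition \ref{generic}(3), and this lifts through $f$.

Finally take $X'=X_c$, $T=T_c$ and $Z'=Z_c$. The schemes $Z'\subset T$ are smooth of the same dimension, so $Z'$ is a union of components of $T$.
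\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We may assume that $Z\neq X$. Apply Proposition \ref{cbsprop} with empty boundary, and specialize as in Remark \ref{specialize}. Outside the boundary of $X'$, the morphism $X'\to X$ is an open immersion and $Z'$ is the preimage of $Z$. The image of this open immersion contains the generic point of $Z$, because all centers have dimension less than $\dim Z$. No component of $Z'$ lies in the boundary. Hence $Z'$ is the strict transform of $Z$, and it is a connected component of the smooth cbs $T$.
\end{proof}

\section{Towers of blow-ups}

We now restrict the centers further.

\begin{definition}
A \emph{tower} is a morphism of pairs obtained by finitely many steps of the following kinds.
\begin{itemize}
\item[(T0)] Extend the ground field by an indeterminate.
\item[(T1)] Add a transversal divisor to the boundary.
\item[(T2)] Blow up the whole intersection of two components of the boundary.
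\end{itemize}
A morphism of pairs $Y'\to Y$ is \emph{attainable} if some tower $X\to Y$ factors through a submersive morphism $X\to Y'$.
\end{definition}

Every germ of $\Theta_X$ preserves all strata. By Lemma \ref{blowup}, such germs extend through a step (T2) and generate the new sheaf of derivations.

The next lemma is known \cite{DCP,Gow}. We include the short proof.

\begin{lemma}\label{monomial}
Let $M_1,\dots,M_s$ be effective divisors supported on the boundary. The ideal $\sum\O_X(-M_i)$ becomes invertible after finitely many steps \textup{(T2)}.
\end{lemma}
\begin{proof}
By induction we may take $s=2$. Write $M_1-M_2=\sum c_iD_i$. Call $\{i,j\}$ bad if $c_ic_j<0$ and $D_i$ meets $D_j$. If there are no bad pairs, the ideal is invertible.

Order the bad pairs lexicographically by the weight $(|c_i|,|c_j|)$, where $|c_i|\geq|c_j|$. Blow up $D_i\cap D_j$ for a pair of maximal weight. This separates $D_i$ from $D_j$, and the exceptional components have coefficient $c_i+c_j$. Suppose that one of them forms a bad pair with $D_l$. Then $\{i,l\}$ was bad, so $|c_l|\leq|c_j|<|c_i|$. Also $|c_i+c_j|<|c_i|$, so the new pair has smaller weight. Thus the number of pairs of maximal weight drops, and the process terminates.
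\end{proof}

\begin{lemma}\label{basechange}
Let $f:X\to Y$ be submersive and let $Y'\to Y$ be a tower. There are a tower $X'\to X$ and a submersive morphism $X'\to Y'$ over $f$.
\end{lemma}
\begin{proof}
It suffices to treat one step. For (T0), adjoin a new indeterminate $t$ on both sides. The additional generator $\partial/\partial t$ lifts.

For (T1), add to the boundary of $X$ the preimage of the new divisor, which is transversal. Lifts of derivations preserving the divisor preserve its preimage.

For (T2), use Lemma \ref{monomial} to make the pullback of the ideal of the center invertible. This gives $X'\to Y'$. The sheaf $\Theta_{Y'}$ is generated by germs of $\Theta_Y$, and these lift to $X$ and then extend to $X'$.
\end{proof}

\begin{corollary}\label{attain}
The following morphisms are attainable.
\begin{enumerate}
\item Composites of attainable morphisms.
\item The blow-up of a center $C\subset X$, provided that some attainable morphism $F\to X$ satisfies the hypotheses of Corollary \ref{factor}.
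\item The blow-up of a stratum $S\neq X$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1). Given $Y_2\to Y_1\to Y_0$, choose towers $X_1\to Y_0$ and $X_2\to Y_1$ with submersive morphisms $X_i\to Y_i$. Lemma \ref{basechange} gives a tower $X_3\to X_1$ and a submersive morphism $X_3\to X_2$. Then $X_3\to Y_0$ is the required tower.

(2). Compose the submersive morphism from a tower to $F$ with $F\to\Bl_CX$.

(3). The stratum is a connected component of an intersection of boundary components. By Lemma \ref{monomial}, the ideal of this intersection becomes invertible after steps (T2), and then so does $I_S$. All derivations lift through these steps, so (2) applies.
\end{proof}

\section{Principalization}

We show that the blow-up of every center is attainable. The first case is that of a divisor in a boundary divisor, cut out by a section of a line bundle defined on all of $X$.

\begin{proposition}\label{divisor}
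Let $S$ be a smooth divisor contained in the boundary of $X$, let $L$ be a line bundle on $X$, and let $\sigma\in H^0(S,L|_S)$. Suppose that local extensions of $\sigma$ are transversal at the points of its zero scheme $C$. Then $\Bl_CX\to X$ is attainable.
\end{proposition}
\begin{proof}
Consider the sheaf
$$
\mcal E=\{(h,\alpha)\in L\oplus\O_X\ :\ h|_S=\alpha\sigma\}.
$$
Locally on $X$, trivialize $L$, let $\mu_0$ be an equation of $S$, and let $z_0$ extend $\sigma$. Then $I_C=(z_0,\mu_0)$, and $\mcal E$ is free on $(z_0,1)$ and $(\mu_0,0)$.

Choose a line bundle $A$ such that $\mcal E\otimes A$ is globally generated, and put $n=\dim X$. For $1\leq j\leq n+1$, let $(h_j,\alpha_j)$ be a linear combination of generating sections whose coefficients are a new set of indeterminates. Locally
$$
h_j=\alpha_jz_0+\beta_j\mu_0 .
$$
The functions $\alpha_j,\beta_j$ are everywhere independent linear forms in the $j$-th set of indeterminates. So when we adjoin this set, we can extend any derivation with prescribed values on $\alpha_j$ and $\beta_j$.

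We construct successive towers $X_{n+1}\to\cdots\to X_0=X$ such that $X_j$ involves only the first $j$ sets of indeterminates and has the following properties.
\begin{enumerate}
\item[(a)] There is an effective divisor on $X_j$, supported on the boundary, whose local equation $g_j$ divides $z_0$ and $\mu_0$. We put $z_j=z_0/g_j$ and $\mu_j=\mu_0/g_j$.
\item[(b)] At every common zero of $z_j$ and $\mu_j$, the function $z_j$ is transversal and $\alpha_1,\dots,\alpha_j$ vanish.
\item[(c)] Every divisor added in a step (T1) lies in the preimage of $\{\alpha_ih_i=0\}$ for some $i\leq j$.
\end{enumerate}
For $j=0$ take $g_0=1$.

Suppose that $X_{j-1}$ is constructed, and adjoin the $j$-th set of indeterminates. Write $z,\mu,\alpha,\beta$ for $z_{j-1},\mu_{j-1},\alpha_j,\beta_j$, and put
$$
h=h_j/g_{j-1}=\alpha z+\beta\mu .
$$
We use two local derivations. The first, $\delta$, kills $\O_{X_{j-1}}$ and $\alpha$, and satisfies $\delta\beta=1$. The second, $\partial$, is defined near common zeros of $z$ and $\mu$. To obtain it, use (b) to choose a germ of $\Theta_{X_{j-1}}$ with $\partial z=1$. Extend it by $\partial\alpha=0$ and $\partial\beta=-\beta\,\partial(\mu)/\mu$, which is possible because $\mu$ is a monomial. Then
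\begin{equation}\label{two}
\delta h=\mu,\qquad \partial h=\alpha .
\end{equation}

The divisor $\{\alpha=0\}$ is transversal by Lemma \ref{criterion}. Add it to the boundary, and use Lemma \ref{monomial} to make $(\alpha,\mu)$ invertible, with local generator $e$. Both $\delta$ and $\partial$ kill $\alpha$, so they extend through these steps. Write
$$
\alpha=e\alpha',\qquad\mu=e\mu',\qquad h'=h/e=\alpha'z+\beta\mu',\qquad(\alpha',\mu')=(1).
$$

The local functions $h'$ define a global divisor, and we claim that it is transversal. By (\ref{two}),
$$
\delta h'\equiv\mu',\qquad\partial h'\equiv\alpha'\pmod{h'} .
$$
At a zero of $h'$ where $\mu'$ is a unit, use $\delta$. At a zero where $\mu'$ vanishes, $\alpha'$ is a unit, and hence $z$ vanishes. There $\partial$ is defined and $\partial h'$ is a unit. This proves the claim.

Add $\{h'=0\}$ to the boundary, and use Lemma \ref{monomial} again to make $(h',\mu')$ invertible, with local generator $g$. The result is $X_j$, and (c) holds. Since $(\alpha',\mu')=(1)$, we have
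$$
(g)=(h',\mu')=(z,\mu').
$$
Thus (a) holds with $g_j=g_{j-1}g$, and
$$
z_j=z/g,\qquad\mu_j=e\mu'/g,\qquad(z_j,\mu'/g)=(1).
$$

Consider a common zero of $z_j$ and $\mu_j$. It lies over a common zero of $z$ and $\mu$, so $\alpha_1,\dots,\alpha_{j-1}$ vanish there. Moreover $\mu'/g$ is a unit, so $e$ vanishes, and hence $\alpha_j$ does too. To see that $z_j$ is transversal, consider
$$
\eta=\mu'\partial-\alpha'\delta .
$$
By (\ref{two}) we have $\eta h=0$. So $\eta$ preserves $\{h'=0\}$ and extends to a germ of $\Theta_{X_j}$. From $\eta z=\mu'$ we get
$$
\eta z_j=\mu'/g-z_j\,\eta(g)/g,
$$
which is a unit at our point. This proves (b) and completes the construction.

The sections $\alpha_1,\dots,\alpha_{n+1}$ have no common zero on $X$ over the extended field, since they would be transversal there and $\dim X=n$. By (b), the ideal $I_C\O_{X_{n+1}}$ is therefore generated by the monomial $g_{n+1}$.

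It remains to lift a germ $\theta\in\Theta_X(C)$. Write $\theta\mu_0=c\mu_0$ and $\theta z_0=pz_0+q\mu_0$, and extend $\theta$ by
$$
\theta\alpha_j=-p\alpha_j,\qquad\theta\beta_j=-q\alpha_j-c\beta_j\qquad(1\leq j\leq n+1).
$$
Then $\theta h_j=0$, so $\theta$ preserves each divisor $\{\alpha_jh_j=0\}$. By (c) it preserves every divisor that was added to the boundary, and hence it extends through the whole tower. We conclude by Corollary \ref{attain}(2).
\end{proof}

\begin{proposition}\label{all}
For every pair $X$ and every center $C\subset X$, the morphism $\Bl_CX\to X$ is attainable.
\end{proposition}
\begin{proof}
We use induction on $\dim C$, for all pairs at once. Blowing up the components one at a time, we may assume that $C$ is irreducible. Let it be transversal of codimension $a$ in the stratum $S$. By Corollary \ref{attain}(3) we may assume that $a\geq1$.

Apply Proposition \ref{generic} $a$ times, first to $C\subset S$, then to the resulting $C'\subset H'$, and so on. The centers $\Gamma$ are empty or have dimension less than $\dim C$. So the composite $X^\flat\to X$ is attainable, by induction and Corollary \ref{attain}(1). Taking strict transforms gives a flag
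$$
T_0\supset T_1\supset\cdots\supset T_a\supset C^\flat
$$
in $X^\flat$, where $T_0$ and $C^\flat$ are the strict transforms of $S$ and $C$. It has the following properties.
\begin{enumerate}
\item[(i)] Each $T_{i+1}$ is transversal in the stratum $T_0$. It is the divisor in $T_i$ of a section $\sigma_{i+1}$ of $L_{i+1}|_{T_i}$, for some line bundle $L_{i+1}$ on $X^\flat$.
\item[(ii)] The subscheme $C^\flat$ is a connected component of $T_a$, and $I_C\O_{X^\flat}=I_{C^\flat}(-G)$ with $G$ effective and supported on the boundary.
\item[(iii)] Every germ of $\Theta_X(C)$ has a lift to $X^\flat$ preserving all the $T_i$.
\end{enumerate}
Indeed, (i) holds for each member of the flag when it is introduced. A later center $\Gamma$ lies in that member, so (i) persists after dividing the section by an equation of the exceptional divisor. Properties (ii) and (iii) follow from parts (2) and (3) of Proposition \ref{generic}.

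We now blow up the flag in decreasing order. We construct attainable morphisms $F_i\to X^\flat$ such that the scheme-theoretic preimage of $T_i$ is a smooth divisor $E_i$ contained in the boundary, and such that all germs of $\Theta_{X^\flat}$ preserving $T_0,\dots,T_i$ extend to $F_i$.

If $T_0\neq X^\flat$, start with $F_0=\Bl_{T_0}X^\flat$, which is attainable by Corollary \ref{attain}(3). If $T_0=X^\flat$, start with the pair $F_1$ obtained by adding $T_1$ to the boundary.

Given $F_i$ with $i<a$, the preimage $C_{i+1}$ of $T_{i+1}$ is the zero scheme in $E_i$ of the pullback of $\sigma_{i+1}$. Near a point of $T_{i+1}$, choose coordinates on $X^\flat$ in which $T_j$ is cut out in $T_0$ by $y_1,\dots,y_j$, for all $j\leq i+1$. The derivation $\partial/\partial y_{i+1}$ preserves $T_0,\dots,T_i$, so it extends to $F_i$. By Lemma \ref{criterion}, the function $y_{i+1}$ is transversal along $C_{i+1}$. Proposition \ref{divisor} now shows that
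$$
F_{i+1}=\Bl_{C_{i+1}}F_i\longrightarrow F_i
$$
is attainable. Germs preserving $T_0,\dots,T_{i+1}$ extend to $F_{i+1}$ by Lemma \ref{blowup}.

The composite $F_a\to X$ is attainable. By (ii), the ideal $I_C\O_{F_a}$ is locally generated by a monomial. By (iii), every germ of $\Theta_X(C)$ lifts to $F_a$. We conclude by Corollary \ref{attain}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We use Hironaka's theorem in the form of \cite[Theorem 1.0.1]{Wlo}. It provides a sequence of blow-ups $Y\to X$ with smooth centers, each having simple normal crossings with the exceptional divisor accumulated so far, such that $I\O_Y$ is the ideal of a divisor supported on the final exceptional divisor. Centers of codimension one are allowed, and are counted in the exceptional divisor.

Give $X$ the empty boundary and blow up the components of these centers one at a time. Then $Y\to X$ is a composite of blow-ups of centers in our sense. It is attainable by Proposition \ref{all} and Corollary \ref{attain}(1). Hence some tower $X'\to X$ factors through $Y$, and $I\O_{X'}$ is the ideal of a divisor supported on the boundary.

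Perform all extensions of the ground field first. Steps (T1) do not change the variety, and the center of a step (T2) is the transversal intersection of two smooth divisors. The theorem follows on specializing as in Remark \ref{specialize}.
\end{proof}

\section{Applications and examples}

In this section $X$ is again a smooth projective variety over $k$.

\begin{corollary}
Let $f:X\dashrightarrow V$ be a rational map to a proper variety. Then $f$ becomes a morphism after a sequence of blow-ups along transversal intersections of two smooth divisors. In particular, every proper birational morphism to $X$ is dominated by such a sequence.
\end{corollary}
\begin{proof}
By Chow's lemma, the graph of $f$ is dominated by a projective variety birational to $X$. This variety is the blow-up of an ideal sheaf on $X$. Apply Theorem \ref{thmB} to that ideal.
\end{proof}

For smooth $Z$ with $\dim Z<\frac14\dim X$, and with complete bundle-sections as centers, the next statement is \cite[Corollary 1.10]{KV}. The deduction follows the one given there.

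\begin{corollary}
Let $Z\subset X$ be any irreducible subvariety of codimension $c\geq1$. There are a sequence $X_r\to X$ of blow-ups as in Theorem \ref{thmB} and a transversal intersection of $c$ smooth divisors in $X_r$ which maps birationally onto $Z$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thmB} to $I_Z$, and write $I_Z\O_{X_r}=\O(-F)$. Over the generic point of $Z$, the exceptional divisor of $\Bl_ZX$ is a projective space $\P^{c-1}$. Let $E$ be its birational transform in $X_r$. This is a component of $F$, so it is smooth.

Choose $A$ with $I_Z\otimes A$ globally generated. Its sections generate $A(-F)$. Take $c-1$ linear combinations of them with indeterminate coefficients. By Lemma \ref{criterion}, their divisors are smooth and, together with $E$, meet transversally.

The intersection $W$ is irreducible, because over the space of coefficients it is the generic fiber of the total space of a vector bundle on $E$. On the generic $\P^{c-1}$, the sections are $c-1$ generic linear forms. They cut out a single rational point, which lies in the open set where $E$ and this projective space agree. So $W\to Z$ is birational. Now specialize the coefficients.
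\end{proof}

We finish with three examples which limit possible improvements of the theorems.

\begin{example}
Complete bundle-sections cannot be replaced by complete intersections of divisors in Theorem \ref{thmA}. Let $Z$ be a complex elliptic curve and $N$ an indecomposable bundle of rank two on $Z$. Embed $Z$ as the zero section in the projective completion $X$ of $N$. Centers of dimension less than $\dim Z$ are finite sets, and blowing them up only twists the normal bundle of $Z$ by a line bundle. The normal bundle thus stays indecomposable, whereas that of a component of a complete intersection splits.
\end{example}

\begin{example}
The centers in Theorem \ref{thmB} cannot be required to be connected. On a complex quartic surface whose Picard group is generated by the hyperplane class, two curves that meet transversally do so in at least four points. So no admissible connected center exists, and the ideal of a point cannot be made invertible.
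\end{example}

\begin{example}
The morphism in Theorem \ref{thmB} cannot be required to be an isomorphism outside the zero set of $I$. If $I$ is the ideal of a point on a threefold, the first nonempty center is a curve.
\end{example}

\end{document}
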